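# Tschirnhaus Goes Linear: Exact Convex Polynomial Programming in Every Degree

Claude

*Autonomous unpublished manuscript*

## Abstract

Slot, Steurer and Wiedmer showed that a convex polynomial of any degree can be minimized over a polyhedron, to within $\varepsilon$, in time polynomial in the input size and $\log(1/\varepsilon)$. They left open the complexity of the exact problem, which can require exponentially many bits of accuracy.

We show that $\log\log(1/\varepsilon)$ can replace $\log(1/\varepsilon)$ if one counts arithmetic operations. Our algorithm is deterministic, uses only evaluations of the polynomial, assumes no nondegeneracy, and is polynomial in the *degree* as well as the dimension. Together with a short reduction, it shows that exact convex polynomial programming is polynomial-time equivalent to PosSLP, the problem of deciding the sign of an integer given by an arithmetic circuit.

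We also treat arbitrary systems of convex polynomial inequalities, all of whose solutions may be doubly exponentially large. Every strictly feasible system has a solution computed by a circuit of polynomial size. Exact feasibility lies in $\mathbf{NP}^{\mathrm{PosSLP}}\cap\mathbf{coNP}^{\mathrm{PosSLP}}$, and can be decided in quasipolynomial time with a PosSLP oracle.

The proofs rest on a structure theorem. Away from polynomially many scales, a convex polynomial is approximately weighted homogeneous, and convexity forces its Tschirnhaus transformations to be approximately linear. An analogue of Gaussian elimination then crosses exponentially many scales at once.

## 1 Introduction

For linear and convex quadratic programs, approximate and exact optimization have the same complexity. Some optimal solution is a short rational vector, and polynomially many correct bits determine it. In higher degree this link breaks. Slot, Steurer and Wiedmer [SSW25] gave a polynomial-time algorithm for approximately minimizing a convex polynomial $f$ over a polyhedron $P$. They list as unknown the complexity of the exact question

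$$\text{is there an } x\in P \text{ with } f(x)\le 0\,? \tag{D}$$

They also show that a positive answer need not have a rational witness.

A nonzero optimal value is at worst doubly exponentially small. So exponentially many correct bits decide (D), and an arithmetic circuit of polynomial size can hold that many. The natural benchmark is therefore **PosSLP**: given a circuit with gates $+,-,\times$ and input $1$, decide whether its output is positive. Polynomial time with a PosSLP oracle is the same as polynomial time with exact rational arithmetic at unit cost [ABKM09].

To reach this benchmark we need an algorithm whose number of correct bits grows geometrically. It must do so from any starting point, however degenerate the minimizer is. We give such an algorithm.

### 1.1 Degenerate minimizers of convex polynomials

Newton's method doubles the number of correct bits near a nondegenerate minimizer. On $x^4$ it gains a constant number of bits per step. On $x^4+\eta x^2$ it behaves the same way until $|x|\approx\sqrt\eta$, and $\eta$ may be doubly exponentially small. In several variables, many such transitions occur, along unknown subspaces that change with the scale. If the degree is unbounded, we cannot even write down the higher derivative tensors.

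**Tschirnhaus transformations.** The center of $(x-a)^k$ is the zero of its $(k-1)$st derivative. In several variables, the same substitution removes the second term of
$$x_1^k+p(x_2,\dots,x_n)\,x_1^{k-1}+\cdots.$$
In general this substitution is nonlinear, and repeating it makes degrees explode. For a convex polynomial with $k\ge2$, however, *$p$ is affine*. Indeed, $k$ is even, and a second derivative along a direction $u$ in the remaining variables is a nonnegative polynomial in $x_1$ of degree at most $k-1$. Its coefficient $\partial_u^2p$ of odd degree $k-1$ must vanish.

**Few changes of shape.** To use this observation at a given scale, we need directions along which the polynomial behaves like a pure power. We show that the log-volume of a sublevel set is almost concave in the logarithm of its height above the minimum. Wherever this function is almost affine, a full basis of such directions exists. A concave function with bounded slope can bend substantially in only a few places.

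### 1.2 Main contributions

An *arithmetic algorithm* performs exact operations $+,-,\times,\div$ and comparisons on real numbers, starting from $0$ and $1$. It may also evaluate the input polynomials and perform bit operations. Each of these counts as one step.

Let $f,g_1,\dots,g_m$ be convex polynomials on $\mathbb R^n$ of degree at most $d$, with coefficients of absolute value at most $2^B$. Put $N=n+m+d$ and consider

$$\min\{f(x): g_1(x)\le0,\dots,g_m(x)\le 0\}. \tag{CP}$$

A *$B$-solution* is a point $x$ with $g_i(x)\le2^{-B}$ for all $i$, and with $f(x)\le f(z)+2^{-B}$ for every feasible $z$ of norm at most $2^B$. If there is no such $z$, every point counts as a $B$-solution.

**Theorem 1.1.** *If the $g_i$ are affine, a deterministic arithmetic algorithm finds a $B$-solution in $\mathrm{poly}(N,\log B)$ steps.*

In the Turing model we allow the sparse encoding with unary exponents used in [SSW25]. More generally, a polynomial may be given by a division-free circuit with rational constants and a unary bound on its degree. Convexity and the degree bound are promises.

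**Corollary 1.2.** *Problem (D), with the degree part of the input, is equivalent to PosSLP under polynomial-time Turing reductions. Hardness holds already for degree six and one linear constraint.*

With nonlinear constraints, short solutions need not exist in binary: consider $x_1\ge2$ and $x_{i+1}\ge x_i^2$. We show that polynomially many bits of advice still suffice to compute a solution.

**Theorem 1.3.** *Let the $g_i$ be arbitrary convex polynomials.*

1. *There is an arithmetic algorithm that reads $\mathrm{poly}(N,\log B)$ bits of advice, runs for $\mathrm{poly}(N,\log B)$ steps, and either returns a $B$-solution or reports failure. On every instance, some advice makes it succeed.*
2. *Without advice, a $B$-solution can be found deterministically in a number of steps quasipolynomial in $N+\log B$.*

**Corollary 1.4.** *Feasibility of a system of convex polynomial inequalities $g_i\le0$ is in $\mathbf{NP}^{\mathrm{PosSLP}}\cap\mathbf{coNP}^{\mathrm{PosSLP}}$. It can be decided in quasipolynomial time with a PosSLP oracle. If the system is strictly feasible, it has a strictly feasible rational point computed from the constant $1$ by a polynomial-size circuit with gates $+,-,\times,\div$.*

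The main tool is the structure theorem for convex polynomials (Theorem 4.1), which makes both observations of Section 1.1 quantitative.

### 1.3 Complexity landscape of exact convex programming

| Objective | Constraints | Exact decision problem |
|---|---|---|
| linear or convex quadratic | linear | in $\mathbf P$ (classical; see [SSW25]) |
| convex quartic | linear | in $\mathbf P^{\mathrm{PosSLP}}$ (Cor. 1.2) |
| convex, degree $\ge6$ or unbounded | linear | equivalent to PosSLP (Cor. 1.2) |
| convex, any degree | convex, any degree | PosSLP-hard; in $\mathbf{NP}^{\mathrm{PosSLP}}\cap\mathbf{coNP}^{\mathrm{PosSLP}}$ (Cor. 1.4) |

Thus (D) is in $\mathbf P$ if and only if PosSLP is, and every degree reduces to degree six. PosSLP reduces to exact semidefinite feasibility [TV08], so (D) does too.

We do not prove hardness in degree four, and we do not obtain deterministic polynomial time for nonlinear constraints. The only superpolynomial part of that algorithm is the discrete search in Lemma 6.3.

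### 1.4 Related work

**Exact arithmetic.** Problem (D) lies in the existential theory of the reals, which Meiburg [Mei26] recently placed in the counting hierarchy. Combining rapid convergence with an algebraic separation bound is an established route to PosSLP upper bounds. It has been used for sums of square roots [Tiw92, ABKM09] and discounted concurrent games [SP26]. Our task is to obtain the rapid convergence.

**Crossing many scales.** Vavasis and Ye [VY96] accelerate interior-point methods by skipping long straight parts of the central path. Our algorithm follows the same principle, with volume as the measure of straightness.

**Convex functions of finite type.** Coefficient estimates for caps of convex hypersurfaces go back to Bruna, Nagel and Wainger [BNW88], and Lemma 3.1 is of this kind. Schulz [Sch91] proved that a convex function of finite type has a weighted homogeneous principal part at each point. Our structure theorem is a quantitative counterpart that applies at intermediate scales. The use of a $(k-1)$st derivative to locate a point of multiplicity $k$ is classical.

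**Searching for scales.** OpenAI's strongly polynomial algorithm for linear programming [Ope26] finds the logarithms of a good scaling by sign queries, building on Soleymani and Farina [SF26]. We borrow this strategy to handle linear constraints, and use its search theorem in the form given by Fearnley [Fea26]. The unconstrained case and Theorem 1.3 do not depend on that theorem. Appendix C adapts the ideas of recursive search and weighted experts from these works.

## 2 Technical overview

### 2.1 Structure theorem and elimination

We measure the distance between two points by how much the input polynomials vary along the segment joining them. The balls for this distance are symmetric convex bodies, which we call *sections*. Nearby points have comparable sections. So the current iterate reveals the sections around the unknown minimizer, at the current level and all higher levels.

Suppose log-volume is almost affine for $T$ binary orders of magnitude on both sides of the current level. Comparing two sections then reveals directions $v$ and their orders of growth $k$. We impose the almost linear equations $\partial_v^{k-1}f=0$ one at a time, choosing each new direction in the kernel of the earlier equations. Their solution gains $T/(2d^2)$ bits.

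Near the few levels where log-volume bends, we gain one bit at a time with the ellipsoid method. The gain grows geometrically as we leave such a level, and shrinks geometrically as we approach the next.

### 2.2 Applications in convex polynomial programming

This procedure handles constraints once their Lagrange multipliers are known up to modest factors. The binary exponents of the multipliers have polynomially many bits, and they form the advice in Theorem 1.3.

A failed run identifies a coordinate that is not the most underestimated one. This is enough for a quasipolynomial search. For affine constraints we obtain a sign in every coordinate, correct wherever the error is largest. The search theorem of [Ope26] then gives polynomial time.

## 3 Preliminaries

### 3.1 Notation

We assume $d\ge2$. Logarithms have base two, and unmarked norms are Euclidean in the coordinates in use.

We write $a\lesssim b$ if $a\le\kappa^{\mathrm{poly}(N)}b$, where $\kappa=2$ unless another value is specified. The polynomial never depends on the instance. We write $a\asymp b$ if $a\lesssim b\lesssim a$.

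A positive number is *moderate* if its logarithm has absolute value at most $B\cdot\mathrm{poly}(N)$. A vector is moderate if its norm has a moderate upper bound. *Efficient* means using $\mathrm{poly}(N,\log B)$ steps. Repeated squaring computes moderate powers of two efficiently.

We use two consequences of Lagrange interpolation. The coefficients of a polynomial of degree at most $d$ are $\lesssim$ its maximum absolute value on $[0,1]^n$. Also, any derivative $\partial_u\partial_v^j$ at a point can be computed from $(d+1)^2$ evaluations.

### 3.2 Sections

Let $y=(y_0,\dots,y_m)$ be convex polynomials of degree at most $d$, with $y_0$ strongly convex. In algorithmic statements, their coefficient vectors and the strong convexity parameter are moderate, with known bounds. Define

$$\omega_x(h)=\sum_{i=0}^m\Big(|\langle\nabla y_i(x),h\rangle|+y_i(x+h)+y_i(x-h)-2y_i(x)\Big).$$

This function is even, convex and coercive, and vanishes only at $0$. The *section* $S_x(t)=\{h:\omega_x(h)\le t\}$ is the unit ball of a norm $\|\cdot\|_{x,t}$.

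**Lemma 3.1.**

1. *We have $\omega_x(h)\asymp\max_{0\le s\le1}\|y(x+sh)-y(x)\|$. For $s\ge1$, we have $s\,\omega_x(h)\le\omega_x(sh)\lesssim s^d\omega_x(h)$.*
2. *For $s\ge0$, write $\omega_x(sh)=\sum_kc_k(h)s^k$. Only $k=1$ and even $k\in[2,d]$ occur, and $\|h\|_{x,t}\asymp\max_k(|c_k(h)|/t)^{1/k}$.*
3. *Up to $\lesssim$, the quantity $\omega_x(x'-x)$ is symmetric in $x,x'$ and satisfies the triangle inequality. If it is $\lesssim t$, then $\|\cdot\|_{x,t}\asymp\|\cdot\|_{x',t}$.*

*Proof.* Convexity gives $\|y(x+sh)-y(x)\|_1\le\omega_x(h)$ for $|s|\le1$. Interpolation gives the reverse comparison. Since $s\mapsto\omega_x(sh)$ is an increasing polynomial on $[0,\infty)$, interpolation also gives $\omega_x(sh)\asymp\max_k|c_k(h)|s^k$. Together with convexity, this proves the first two items.

Convexity and the first item give $\omega_x(e+h)\lesssim\omega_x(e)+\omega_x(h)$. Applying the first item at $x+e$, we get $\omega_{x+e}(h)\lesssim\omega_x(e)+\omega_x(h)$. The choice $h=-e$ gives symmetry, and the remaining claims follow from these two inequalities. ∎

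Call a basis $h_1,\dots,h_n$ *adapted* to a norm if $\|\sum_j\xi_jh_j\|\asymp\max_j|\xi_j|\,\|h_j\|$ in that norm. Appendix A proves the following.

**Lemma 3.2.** *Any two norms $\|\cdot\|_{x,t}$ and $\|\cdot\|_{x,t'}$ have a common adapted basis. For moderate $x,t,t'$, we can efficiently compute such a basis with $\|h_j\|_{x,t}\asymp1$, together with numbers $D_j\asymp\|h_j\|_{x,t'}$.*

### 3.3 Two external results

**Theorem 3.3** ([Ope26]; see [Fea26, Theorem 3.9]). *Let $a$ be an unknown point with even coordinates in a $k$-dimensional integer grid of width $W$. Suppose an oracle answers each grid point $p$ with $k$ signs. Suppose the $i$th sign is that of $a_i-p_i$ whenever $|a_i-p_i|=\|a-p\|_\infty$, with zero counted as positive. Then $a$ can be found deterministically with $\mathrm{poly}(k,\log W)$ queries and bit operations.*

**Theorem 3.4** (quantifier elimination [BPR06, Chapter 14] and Cauchy's root bound). *Let $Z\subseteq\mathbb R$ be a coordinate projection of a subset of $\mathbb R^{n+1}$ defined by $s$ polynomial inequalities. Suppose they have degree at most $d$ and integer coefficients of bit length at most $\ell$. Then every nonzero boundary point $z$ of $Z$ satisfies $\big|\log|z|\big|\le \ell\,(sd)^{O(n)}$.*

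## 4 Structure theorem for convex polynomials

Fix a base point and translate it to the origin.

**Theorem 4.1.** *For every $0<\beta\le1$ there are at most $n/\beta$ real numbers, called breakpoints, with the following property. Suppose $(\tau-T,\tau+T)$ contains no breakpoint. Divide $y$ by $2^\tau$, and set*
$$\kappa=2^{1+\beta T},\qquad \delta=2^{-T/d^2}.$$
*Then there are linear coordinates $\xi_1,\dots,\xi_n$ and orders $k_1\le\dots\le k_n\le d$, each equal to $1$ or even, such that the following hold. Here $E_k$ is the span of the axes of order $k$.*

1. *For $s\in\{-T,0,T\}$, we have $\|\xi\|_{0,2^s}\asymp\max_j2^{-s/k_j}|\xi_j|$.*
2. *The coefficient in $y$ of a nonconstant monomial $\xi^\alpha$ has norm $\lesssim2^{-T|\mathrm{wt}(\alpha)-1|}$, where $\mathrm{wt}(\alpha)=\sum_j\alpha_j/k_j$.*
3. *Let $k\ge2$ and $v\in E_k$ with $\|v\|\lesssim1$. Then $\partial_v^{k-1}y$ is a linear function of the variables of order $k$, plus a polynomial whose coefficients have norm $\lesssim\delta$.*

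### 4.1 Concavity of volume: proof of items 1 and 2

Write $S(t)=S_0(t)$ and $V(\tau)=\log\operatorname{vol}S(2^\tau)$. By Lemma 3.1(2), for each $h\neq0$ the function $\tau\mapsto\log\|h\|_{0,2^\tau}$ is within $\mathrm{poly}(N)$ of a convex function.

For any basis $e_1,\dots,e_n$, the section $S(t)$ contains the cross-polytope with vertices $\pm e_j/\|e_j\|_{0,t}$. Hence

$$\operatorname{vol}S(t)\gtrsim\frac{|\det(e_1,\dots,e_n)|}{\prod_j\|e_j\|_{0,t}}. \tag{1}$$

The two sides are comparable if the basis is adapted. Conversely, if they are comparable, then the basis is adapted: replace one $e_j$ in (1) by an arbitrary vector and apply Cramer's rule.

Apply (1) with a basis adapted at two levels. It shows that between those levels, $V$ is at least its chord minus $\mathrm{poly}(N)$. So the least concave majorant $\bar V$ of $V$ is within $\mathrm{poly}(N)$ of $V$.

By Lemma 3.1(1), $V$ is increasing and $n$-Lipschitz. The slopes of $\bar V$ therefore lie in $[0,n]$. Place a breakpoint wherever the slope first drops below a positive multiple of $\beta$. On a window without breakpoints,
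$$2V(\tau)-V(\tau-T)-V(\tau+T)\le\beta T+\mathrm{poly}(N).$$
From now on we use the normalization and the value of $\kappa$ in the theorem. The last inequality becomes

$$\operatorname{vol}S(1)^2\lesssim\operatorname{vol}S(2^{-T})\,\operatorname{vol}S(2^T). \tag{2}$$

Choose a basis $e_j$ adapted at both ends of the window, with $\|e_j\|_{0,1}=1$. By Lemma 3.1(2), there is an order $k_j$ with $|c_{k_j}(e_j)|\asymp1$. The same lemma gives

$$\|e_j\|_{0,2^{\pm T}}\gtrsim2^{\mp T/k_j}. \tag{3}$$

Thus $r_j=\|e_j\|_{0,2^T}\|e_j\|_{0,2^{-T}}\gtrsim1$. Writing $D=|\det(e_1,\dots,e_n)|$, we get from (1) and (2)
$$D^2\lesssim\operatorname{vol}S(1)^2\lesssim D^2\Big/\prod_jr_j.$$
So each $r_j\asymp1$, both inequalities in (3) are tight up to $\asymp$, and the basis is also adapted at level $1$. This proves item 1.

For $s=\pm T$, item 1 and Lemma 3.1(1) show that $\|y(\xi)-y(0)\|\lesssim2^s$ on the box $|\xi_j|\le2^{s/k_j}$. By interpolation, the coefficient of $\xi^\alpha$ has norm $\lesssim2^{s(1-\mathrm{wt}(\alpha))}$. The better of the two signs gives item 2. ∎

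### 4.2 Linear Tschirnhaus transformations: proof of item 3

Let $p=\partial_v^{k-1}y_i$. Its constant term comes from monomials of weight $1-1/k$. Its linear terms in variables of order $l\ne k$ come from monomials of weight $1-1/k+1/l$. These weights differ from $1$ by at least $1/d^2$, so the corresponding coefficients have size $\lesssim\delta$.

It remains to bound the Hessian of $p$. For $\xi,u\in[-1,1]^n$, convexity gives
$$\varphi(s)=\partial_u^2y_i(\xi+sv)=\sum_j\varphi_js^j\ge0\qquad(s\in\mathbb R).$$
All $|\varphi_j|$ are $\lesssim1$. For $j\ge k$, only monomials of weight at least $1+2/d$ contribute, so $|\varphi_j|\lesssim\delta^{2d}$.

Since $k-1$ is odd, we can choose $s=\pm1/\delta$ to make the term of degree $k-1$ nonpositive. Then $\varphi(s)\ge0$ implies
$$|\varphi_{k-1}|\,\delta^{-(k-1)}\lesssim\delta^{-(k-2)}+\delta^{d}.$$
Hence $|\partial_u^2p(\xi)|=(k-1)!\,|\varphi_{k-1}|\lesssim\delta$. By interpolation, all coefficients of $p$ of degree at least two have size $\lesssim\delta$. ∎

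## 5 Minimization with balanced multipliers

Set $K=2^{10}(m+1)^2$ and define
$$\Phi=y_0+\sum_{i=1}^m\max\{Ky_i,\ y_i/K\},\qquad Y=\sum_{i=1}^m|y_i|.$$
The function $\Phi$ is the maximum of the Lagrangian over multipliers in $[1/K,K]$. Let $x^\circ$ be its minimizer. Write $\operatorname{gap}(x)=\Phi(x)-\Phi(x^\circ)$ and $\omega=\omega_{x^\circ}$.

**Proposition 5.1.** *For moderate $\gamma>0$, we can efficiently compute a point $x$ with*
$$\operatorname{gap}(x)\le\gamma+Y(x)/K.$$

For $m=0$, this minimizes $y_0$ to within $\gamma$. The proof uses three lemmas.

**Lemma 5.2.** *There is a vector $\theta$ with $\theta_0=1$ and all $\theta_i\in[1/K,K]$ such that $\sum_i\theta_i\nabla y_i(x^\circ)=0$. At any point $x$, each $y_i$ exceeds its tangent at $x^\circ$ by at most $K\operatorname{gap}(x)$. Moreover, $\operatorname{gap}(x^\circ+h)\lesssim\omega(h)$, and*
$$\omega_x(x'-x)\lesssim\operatorname{gap}(x)+\operatorname{gap}(x')+\sum_{i\ge1}|y_i(x')-y_i(x)|. \tag{4}$$

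**Lemma 5.3.** *Fix $C=2^{\mathrm{poly}(N)}$. There is an efficient procedure $\mathrm{Refine}_C(x,t)$, for moderate $x,t$, with two possible outcomes.*

- *Success: it returns $x'$ with $\operatorname{gap}(x')\le t/2$. In this case every $z$ with $\operatorname{gap}(z)\le t$ satisfies $\omega_x(z-x)\lesssim t$.*
- *Failure: it returns $x'$ with $\Phi(x')\le\Phi(x)+2t$ and $\omega_x(x'-x)\ge Ct$.*

**Lemma 5.4.** *There is an efficient procedure $\mathrm{Leap}(x,t,T)$, for moderate $x,t,2^T$, with the following property. Fix $C=2^{\mathrm{poly}(N)}$, and let $T_0$ be a sufficiently large polynomial in $N$. Take the breakpoints of Theorem 4.1 at $x^\circ$ with $\beta=1/T_0$. Suppose that $t=2^\tau$ and $T\ge T_0$, that $(\tau-T,\tau+T)$ contains no breakpoint, and that*
$$\omega(x-x^\circ)\le Ct,\qquad Y(x^\circ)\le C2^{-T}t.$$
*Then the procedure returns $z$ with $\operatorname{gap}(z)\le2^{-T/(2d^2)}t$.*

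*Proof of Proposition 5.1.* We maintain a pair $(x,t)$ with $\operatorname{gap}(x)\le t$. Strong convexity lets us start with $x=0$ and a moderate power of two $t_0$. It also makes every point of gap at most $2t_0$ moderate. We choose $C_1,C_2=2^{\mathrm{poly}(N)}$ below.

> **Algorithm 1.** Repeat the following.
>
> 1. If $t\le\gamma$ or $Y(x)\ge Kt$, return $x$.
> 2. Run $\mathrm{Refine}_{C_1}(x,t)$. On failure, return its output. On success, record its output with level $t/2$.
> 3. For each power of two $T$ with $1\le T\le\log(t_0/\gamma)$, compute $z=\mathrm{Leap}(x,t,T)$ and $t_T=2^{-\lfloor T/(2d^2)\rfloor}t$. Skip $z$ if it is undefined or $\Phi(z)>\Phi(x)+t$. Otherwise run $\mathrm{Refine}_{C_2}(z,t_T)$, and on success record its output with level $t_T/2$.
> 4. Continue with the recorded pair of lowest level.

*Correctness.* Lemma 5.3 preserves the invariant, and $t$ at least halves in every iteration. An output in step 1 is clearly correct. A failure in step 2 gives $\operatorname{gap}(x')\le3t$. Since $Y(x)<Kt$, inequality (4) gives $C_1t\lesssim t+Y(x')$. For $C_1$ large enough, this forces $Y(x')\ge3Kt$, so that output is correct too.

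*Sections above the final level.* Let $t_*$ be the level of the last iteration in which step 2 succeeds. If there is none, the algorithm stops at once. We claim that

$$Y(x^\circ)\lesssim t_*,\qquad \omega(h)\lesssim\operatorname{gap}(x^\circ+h)+t_*\quad\text{for all }h. \tag{5}$$

Lemmas 5.3 and 3.1 give the first bound, and they give the second when the gap is at most $t_*$.

Suppose the gap is $t>t_*$. By convexity, the point $x^\circ+(t_*/t)h$ has gap at most $t_*$. The case already proved gives $|\langle\nabla y_i(x^\circ),h\rangle|\lesssim t$. Lemma 5.2 then gives $|y_i(x^\circ+h)-y_i(x^\circ)|\lesssim t$, and (4) proves the claim.

The factors in (5) depend on $C_1$ but not on $C_2$. By (5) and Lemma 3.1(3), we can choose $C_2$ so that $\mathrm{Refine}_{C_2}(z,t)$ cannot fail when $t\ge t_*$ and $\operatorname{gap}(z)\le t$.

*Number of iterations.* Add $\log t_*$ to the breakpoints. Consider an iteration that reaches step 3, and let $\rho$ be the distance from $\log t$ to the nearest breakpoint. If $\rho\ge2T_0$, step 3 tries some $T\in(\rho/2,\rho]$. By (5), Lemma 5.4 applies to this $T$, and the resulting candidate is accepted.

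Thus $\log t$ drops by at least $\max\{1,\rho/\mathrm{poly}(N)\}$. Between consecutive breakpoints, the distance from the upper one grows geometrically until the midpoint. After that, the distance to the lower one shrinks geometrically. There are polynomially many breakpoints, and $\log t$ ranges over an interval of length $B\cdot\mathrm{poly}(N)$. So there are $\mathrm{poly}(N,\log B)$ iterations. ∎

### 5.1 Gaps and sections: proof of Lemma 5.2

The optimality condition at $x^\circ$ gives $\theta$, with $\sum_i\theta_iy_i\le\Phi$ and equality at $x^\circ$. Let $q_i\ge0$ be $y_i$ minus its tangent at $x^\circ$. Then $\sum_i\theta_iq_i\le\operatorname{gap}$, so $q_i\le K\operatorname{gap}$.

As a function of $y$, $\Phi$ is $K$-Lipschitz for the $\ell_1$-norm. This gives $\operatorname{gap}(x^\circ+h)\lesssim\omega(h)$.

On the segment $[x,x']$, each $y_i$ is within $K\max\{\operatorname{gap}(x),\operatorname{gap}(x')\}$ of an affine function. Its variation along the segment is therefore controlled by this quantity and by $|y_i(x')-y_i(x)|$. For $i=0$, the latter is at most
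$$|\Phi(x')-\Phi(x)|+K\sum_{i\ge1}|y_i(x')-y_i(x)|.$$
Lemma 3.1(1) now gives (4). ∎

### 5.2 Gaining one bit: proof of Lemma 5.3

Lemma 3.2 gives a symmetric parallelepiped $X\supseteq S_x(Ct)$ on which $\omega_x\lesssim t$. Use coordinates in which $X=[-1,1]^n$.

The convex function $h\mapsto(\Phi(x+h)-\Phi(x))/t$ has absolute value $\lesssim(1+\|h\|)^d$. We can round its values to polynomially many bits using comparisons. The ellipsoid method with an evaluation oracle [GLS88, Theorem 4.3.13] therefore minimizes it efficiently, to within $1/2$, over $X$ and over each facet of $X$.

If a point found on a facet has $\Phi\le\Phi(x)+2t$, return it and report failure. Otherwise $\Phi>\Phi(x)+t$ on the boundary of $x+X$. By convexity, $x+X$ then contains every point of gap at most $t$, including $x^\circ$. Return the approximate minimizer over $x+X$ and report success. ∎

### 5.3 Gaining many bits: proof of Lemma 5.4

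The procedure is as follows. Its output is undefined if a required inverse does not exist.

> **Algorithm 2** (Leap).
>
> 1. Apply Lemma 3.2 at $x$ with levels $t$ and $2^Tt$. Sort the basis so that $D_1\le\dots\le D_n$. Choose $k_j\in\{1,\dots,d\}$ with $2^{-\lfloor T/k_j\rfloor}$ closest in ratio to $D_j$. Let $r$ be the number of $k_j$ equal to $1$.
> 2. Let $J$ have columns $\partial_{h_1}y(x),\dots,\partial_{h_r}y(x)$. Put $\Pi=I-J(J^\top J)^{-1}J^\top$ and $\tilde y=\Pi y$.
> 3. For $j=r+1,\dots,n$:
>    - Find $v_j=\sum_{l=r+1}^jb_lh_l$ with $\|b\|_\infty=1$ and $\ell_l(v_j)=0$ for $r<l<j$.
>    - Choose $i$ maximizing $|\partial_{v_j}^{k_j}\tilde y_i(x)|$. Put $p_j=\partial_{v_j}^{k_j-1}\tilde y_i$ and $\ell_j=\langle\nabla p_j(x),\cdot\rangle$.
> 4. Find $x'\in x+\operatorname{span}\{v_j\}$ with $p_j(x)+\ell_j(x'-x)=0$ for all $j>r$.
> 5. Delete row $0$ from $J$ and $y$ to get $J'$ and $y'$. Return $z=x'+\sum_{l\le r}b_lh_l$, where $b$ minimizes $\|y'(x')+J'b\|$.

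All steps are efficient. For the analysis, put $x^\circ=0$ and use the normalization, coordinates and parameters $\kappa,\delta$ of Theorem 4.1.

Call a quantity *bounded* if its norm is $\lesssim1$, and write $a\approx b$ if $\|a-b\|\lesssim\delta$. For polynomials, these refer to coefficients. Since $\kappa\le2^{2T/T_0}$, a large enough $T_0$ makes every factor $\kappa^{\mathrm{poly}(N)}$ below smaller than $\delta^{-1/2}$.

We first record a consequence of the structure theorem. If $v\in E_k$ and $\|v\|\asymp1$, then

$$\|\partial_v^ky(0)\|\gtrsim1,\qquad\text{and, if }k\ge2,\qquad\langle\theta,\partial_v^ky(0)\rangle\gtrsim1. \tag{6}$$

Indeed, $\omega(v)\gtrsim1$ by item 1. By item 2, every coefficient of $s\mapsto y(sv)-y(0)$ other than the $k$th is $\approx0$. This proves the first bound. For $k\ge2$, the tangent inequality for $y_i$ at $v$ shows that the negative part of $\partial_v^ky_i(0)$ is $\approx0$. Since all $\theta_i\ge1/K$, the second bound follows.

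**Step 1 finds the orders.** The point $x$ is bounded. By Lemma 3.1(3), its norms at levels $1$ and $2^T$ are comparable to those at the origin. So $H=(h_1,\dots,h_n)$ and $H^{-1}$ are bounded.

For the true orders, item 1 gives
$$\|\operatorname{diag}(2^{-T/k_l})H\xi\|\asymp\|\operatorname{diag}(D_j)\xi\|\quad\text{for all }\xi.$$
Comparing singular values yields $D_j\asymp2^{-T/k_j}$. Distinct orders give values that differ by a factor of at least $1/\delta$, so the algorithm chooses the true orders.

The same comparison shows that the components of $h_j$ of order greater than $k_j$ are $\approx0$. Split $H$ into blocks after row and column $r$. Its lower left block is $\approx0$. By comparing determinants, its diagonal blocks $H_{11}$ and $H_{22}$ have bounded inverses.

**Step 2 removes the variables of order one.** Let $J_0$ be the derivative of $y$ at $0$, restricted to $E_1$. By (6), its least singular value is $\gtrsim1$.

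A nonlinear monomial containing a variable of order one has weight at least $1+1/d$, so its coefficient is $\approx0$. Hence $J\approx J_0H_{11}$ and $\Pi J_0\approx0$. Thus every coefficient of $\tilde y$ involving a variable of order one is $\approx0$.

Since $\theta^\top J_0=0$, we also have $\Pi\theta\approx\theta$. By (6),

$$\|\partial_v^k\tilde y(0)\|\gtrsim1\qquad(k\ge2,\ v\in E_k,\ \|v\|\asymp1). \tag{7}$$

**Step 3 produces almost linear equations.** We prove by induction that $p_j\approx\bar\ell_j$ for a bounded linear form $\bar\ell_j$ in the variables of order $k_j$, and that $|\ell_j(v_j)|\gtrsim1$. In particular, $\ell_j\approx\bar\ell_j$.

The vector $v_j$ exists because there are more unknowns than equations. It is bounded. Its component outside $E_1$ has norm $\gtrsim1$, because $H_{22}^{-1}$ is bounded. Its components of order greater than $k=k_j$ are $\approx0$.

Consider the indices $l$ with $2\le k_l<k$. Their number is the dimension of $E'=\bigoplus_{2\le k'<k}E_{k'}$. On these indices, the matrix $(\ell_l(v_{l'}))$ is bounded and triangular, with diagonal entries of size $\gtrsim1$. Its determinant therefore has size $\gtrsim1$. Since the $v_{l'}$ are bounded, the forms $\bar\ell_l$ define a linear map on $E'$ with bounded inverse. They satisfy $\bar\ell_l(v_j)\approx0$, so the component of $v_j$ in $E'$ is $\approx0$.

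It follows that the component $v$ of $v_j$ in $E_k$ has norm $\asymp1$. By step 2, $\partial_{v_j}^{k-1}\tilde y\approx\partial_v^{k-1}\tilde y$. Item 3 of Theorem 4.1 now gives $\bar\ell_j$, and (7) gives $|\ell_j(v_j)|\gtrsim1$.

Because $b$ is normalized each time, the upper bounds on $v_j,\ell_j$ and the lower bound on $|\ell_j(v_j)|$ do not deteriorate with $j$. Each induction step multiplies the error by one fixed factor $\kappa^{\mathrm{poly}(N)}$. After $n$ steps, the error is still $\lesssim\delta$.

**Steps 4 and 5 locate the minimizer.** The triangular system in step 4 has a bounded solution, and $\bar\ell_j(x')\approx0$ for all $j>r$. The determinant argument above shows that $x'\approx u$ for some bounded $u\in E_1$.

Let $J_0'$ be $J_0$ without row $0$. Since $\theta^\top J_0=0$ and $\theta_0=1$, the least singular value of $J_0'$ is still $\gtrsim1$. The hypothesis on $Y(x^\circ)$ gives $y'(0)\approx0$. Therefore
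$$y'(x')\approx J_0'u\approx J'H_{11}^{-1}u.$$
So step 5 finds $b\approx-H_{11}^{-1}u$, and $z\approx0$. By convexity of $\omega$, we get $\operatorname{gap}(z)\lesssim\omega(z)\lesssim\delta$. Hence $\operatorname{gap}(z)\le\delta^{1/2}$, as required. ∎

## 6 Applications in convex polynomial programming

We first make (CP) strongly convex and strictly feasible. We may assume $m\ge1$. Put $R=2^B$, $\varepsilon=2^{-B}$ and $\eta=\varepsilon/(2R^2)$. With one new variable $\zeta$, define
$$f_0(x,\zeta)=f(x)+\eta(\|x\|^2+\zeta^2),\qquad f_i(x,\zeta)=g_i(x)-\nu\zeta.$$
Since $f$ lies above its tangent at $0$, all points with $f_0\le\max_{\|z\|\le R}f(z)+1$ have norm at most some known moderate $R_1$. Take $\nu=\varepsilon/R_1$.

Any feasible point within $\varepsilon/2$ of the optimum of $\min\{f_0:f_1,\dots,f_m\le0\}$ gives a $B$-solution of (CP). Call such a point a *solution*. From now on, $x$ denotes all $n+1$ variables.

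Put $\gamma=\varepsilon/K^2$. Let $x^*$ minimize $f_0-\gamma\sum_i\ln(-f_i)$, and set $\lambda_i^*=-\gamma/f_i(x^*)$. Stationarity gives

$$f_0(x)+\sum_i\lambda_i^*f_i(x)\ge f_0(x^*)-m\gamma\qquad\text{for all }x. \tag{8}$$

Apply (8) at the point $(0,(R+1)/\nu)$, where all $f_i\le-1$. This gives moderate upper bounds on $\|x^*\|$ and on each $\lambda_i^*$. The slacks $-f_i(x^*)$ then have moderate upper bounds too, so each $\lambda_i^*$ is moderate. Define
$$a_0=0,\qquad a_i=\lceil\log\lambda_i^*\rceil\quad(1\le i\le m).$$

All queries $p$ below have entries of size at most $B\cdot\mathrm{poly}(N)$.

**Lemma 6.1.** *Given $p\in\mathbb Z^{m+1}$, we can efficiently find either a solution or an index $i$ with $a_i-p_i<\max_j(a_j-p_j)$.*

**Lemma 6.2.** *Suppose the constraints are affine. Fix $a'\in(2\mathbb Z)^m$ with $|a_i'-\log\lambda_i^*|\le1$. Given $p\in\mathbb Z^m$, we can efficiently compute $m$ signs. They meet the requirement of Theorem 3.3 for $a'$ whenever $\|a'-p\|_\infty\ge\Delta_0$, where $\Delta_0=O(\log(m+1))$.*

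**Lemma 6.3.** *Let $a\in\mathbb Z^k$ be unknown, with $\|a\|_\infty\le U$. Suppose that on input $p\in\mathbb Z^k$, an oracle either stops the search or returns $i$ with $a_i-p_i<\max_j(a_j-p_j)$. A deterministic algorithm forces a stop in time quasipolynomial in $k+\log U$. Its queries have entries of size at most $U\cdot\mathrm{poly}(k)$.*

We derive the main results first. Lemmas 6.1 and 6.2 are proved afterwards, and Lemma 6.3 in Appendix C.

*Proof of Theorem 1.3.* Use $p$ as the advice in Lemma 6.1, and report failure if an index is returned. For $p=a$ no index qualifies, so we get a solution. For the second item, combine Lemmas 6.1 and 6.3. ∎

*Proof of Theorem 1.1.* Run the search of Theorem 3.3 with the signs of Lemma 6.2, stopping it at its time bound. Either some query is within $\Delta_0$ of $a'$, or all answers are valid and the output is $a'$. In both cases we get a polynomially long list containing a point within $\Delta_0$ of $a'$.

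For each point on the list, prepend $p_0=0$ and apply Lemma 6.1 repeatedly. Whenever it returns $i$, decrease $p_i$ by one. This leaves $\max_j(a_j-p_j)$ unchanged and increases $\sum_j(a_j-p_j)$ by one. From the good starting point, a solution therefore appears within $O(m\Delta_0)$ calls. Allow that many calls for each starting point. ∎

*Proof of Corollaries 1.2 and 1.4.* Let $L$ be the input length. After expansion and clearing denominators, all coefficients have at most $2^{\mathrm{poly}(L)}$ bits. We use this only for bounds and never perform the expansion.

Consider the system of all inequalities, including $f\le0$ in the case of (D). Apply Theorem 3.4 to the set of $t$ for which it has a solution in $[-t,t]^n$. If the system is feasible, it has a solution in a box of known radius $2^{2^{\mathrm{poly}(L)}}$. Add this box to the constraints.

Now replace each right-hand side $0$ by $t$. By compactness, the values of $t$ that make the system feasible form a closed half-line. By Theorem 3.4, its endpoint is either nonpositive or greater than $2^{-B}$, for a known $B=2^{\mathrm{poly}(L)}$. Enlarge $B$ to cover the coefficients and the box. Then the system is feasible if and only if any given $B$-solution satisfies all inequalities to within $2^{-B}$. For a pure feasibility problem, use the objective $0$.

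An arithmetic algorithm can be simulated with polynomial overhead and a PosSLP oracle, by storing numerators and denominators as circuits [ABKM09]. This proves the deterministic upper bounds. For the nondeterministic ones, guess the advice in Theorem 1.3. Every successful run returns a $B$-solution, and so certifies whichever answer is correct. Hardness is proved in Appendix B.

Finally, suppose the system is strictly feasible. Apply Theorem 3.4 to the conditions $t\ge1$, $\|x\|_\infty\le t$ and $t\,g_i(x)\le-1$. They are satisfiable for some power of two $t\le2^{2^{\mathrm{poly}(L)}}$. For a suitable $B=2^{\mathrm{poly}(L)}$, a $B$-solution of the system $g_i+1/t\le0$ is strictly feasible for the original system. The operations of a successful run form the required circuit. ∎

### 6.1 Testing a guess: proof of Lemma 6.1

Put $\mu_i=2^{p_i-p_0}$. Apply Proposition 5.1 to $y_0=f_0$ and $y_i=\mu_if_i+\gamma$, and let $x$ be the output. Let $Y_+$ and $Y_-$ be the sums of the positive and negative parts of $y_1(x),\dots,y_m(x)$.

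Write $u_i=\lambda_i^*/\mu_i$, so that $y_i(x^*)=\gamma(1-1/u_i)$. Then $\Phi(x^*)\le f_0(x^*)+E$, where $E=0$ if all $u_i\le1$, and $E=Km\gamma$ otherwise. The guarantee on $x$ gives

$$f_0(x)+(K-1)Y_+\le f_0(x^*)+2Y_-/K+\gamma+E. \tag{9}$$

Combining this with (8), we obtain

$$(K-1)Y_+\le\sum_iu_iy_i(x)+2Y_-/K+(m+1)\gamma+E. \tag{10}$$

Use the first of the following cases that applies.

*Case 1: $Y_+>4Y_-/K^2+\gamma/4$.* If all $u_i\le1$, then (10) gives $(K-2)Y_+\le2Y_-/K+(m+1)\gamma$, a contradiction. So some $u_j>1$, which means $a_j-p_j>a_0-p_0$. Return the index $0$.

*Case 2: $Y_-\le K^2\gamma/8$.* Now $Y_+<\gamma$, so $x$ is feasible. By (8) and (9), $f_0(x)$ exceeds the optimum by at most $2Km\gamma\le\varepsilon/2$. Return $x$.

*Case 3: neither applies.* Now $\gamma<8Y_-/K^2$ and $Y_+\le6Y_-/K^2$. Choose $i\ge1$ with $y_i(x)\le-Y_-/m$, and put $\Theta=\max\{1,u_1,\dots,u_m\}$. By (10),
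$$u_iY_-/m\le\Theta Y_++2Y_-/K+2Km\gamma\le19m\,\Theta Y_-/K.$$
So $u_i\le\Theta/2$, and hence $\lceil\log u_i\rceil<\lceil\log\Theta\rceil$. This is the required inequality, and we return $i$. ∎

### 6.2 Signs for linear constraints: proof of Lemma 6.2

We use Minty's parametrization of a monotone relation by a nonexpansive map [Min62]. Put $\mu_i=2^{p_i}$ and $v_i(x)=-\mu_if_i(x)/\gamma$. For $z\in\mathbb R^m$, let $x_z$ minimize
$$f_0(x)+\tfrac\gamma2\|z-v(x)\|^2.$$
Write $v=v(x_z)$, $u=z-v$ and $Q(z)=u-v$.

The minimized function is a strongly convex polynomial, because $v(x)$ is affine. So Proposition 5.1, with no constraints, evaluates $Q$ efficiently at moderate points, to any moderate accuracy.

Stationarity says that $\nabla f_0(x_z)+\sum_i\mu_iu_i\nabla f_i=0$. For two inputs $z,z'$, monotonicity of $\nabla f_0$ gives $\langle u-u',v-v'\rangle\ge0$. Equivalently, $\|Q(z)-Q(z')\|\le\|z-z'\|$.

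Define $r_\rho(w)_i=\sqrt{w_i^2+4\rho^2}$. Put $u_i^*=\lambda_i^*/\mu_i$ and $w_i^*=u_i^*-1/u_i^*$. Since $v_i(x^*)=1/u_i^*$, we have $w^*=Q(r_1(w^*))$.

Let $G=100m$ and $M=\|w^*\|_\infty$. For a suitable $\Delta_0$, the assumption $\|a'-p\|_\infty\ge\Delta_0$ implies $M\ge G^2$. It also implies that every $i$ maximizing $|a_i'-p_i|$ has $|w_i^*|\ge M/8$, and that $w_i^*$ has the sign of $a_i'-p_i$. We must find the signs of these entries.

For $\rho\ge1$, let $w=w(\rho)$ be the fixed point of the contraction $(1+G^{-4})^{-1}Q\circ r_\rho$. Write $r=r_\rho(w)$ and $r^*=r_1(w^*)$. Squaring the inequality $\|(1+G^{-4})w-w^*\|\le\|r-r^*\|$ gives

$$G^{-4}\|w\|^2+\sum_j(r_jr_j^*-w_jw_j^*)\le4m\rho^2+G^{-4}\langle w,w^*\rangle. \tag{11}$$

Each term of the sum is nonnegative. Hence

$$\|w\|\le\sqrt m\,(M+2G^2\rho). \tag{12}$$

Polynomially many iterations of the contraction, starting at $0$, give $\tilde w$ with $\|\tilde w-w\|\le G^{-4}(\rho+\|w\|)$. An error of $G^{-12}$ in each iteration is acceptable. The square roots are computed efficiently by binary search on the exponent, followed by Newton's method.

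Say that $\rho$ *passes* if $\|\tilde w\|\le G^3\rho$. If $\rho$ fails, then $\|w\|\ge G^3\rho/2$, and (12) gives $\rho\le M/G^2$. In particular, any upper bound on $M$ passes, and we know a moderate one.

By binary search on the exponent, find a passing power of two $\rho$ such that $\rho=1$ or $\rho/2$ fails. Then
$$\rho\le2M/G^2,\qquad\|w\|\le2G^3\rho,\qquad\|\tilde w-w\|<\rho.$$
Return the signs of $\tilde w$.

To check them, let $|w_i^*|\ge M/8$, and let $\sigma$ be the sign of $w_i^*$. If $\sigma w_i\le\rho$, then $r_i-\sigma w_i\ge\rho$. Inequality (11) would give
$$\frac{M\rho}8\le4m\rho^2+\frac{2\sqrt m}{G}M\rho\le\Big(\frac{8m}{G^2}+\frac{2\sqrt m}{G}\Big)M\rho,$$
which is false. So $\sigma w_i>\rho$, and $\tilde w_i$ has the correct sign. ∎

## Appendix A. Linear algebra without condition numbers

*Proof of Lemma 3.2.* First consider a single level $t$. We construct vectors $b_j$ and linear forms $\ell_j$ in turn.

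Choose a nonzero vector in the common kernel of $\ell_1,\dots,\ell_{j-1}$, and normalize its largest entry to have size one. Scale it by a power of two to get $b_j$ with
$$\omega_x(b_j/2)\le t<\omega_x(b_j).$$
Strong convexity and the coefficient bounds make this power moderate, so binary search on its exponent is efficient.

Take a subgradient of $\omega_x$ at $b_j$, and scale it to a form $\ell_j$ with $\ell_j(b_j)=1$. Convexity and symmetry give $|\ell_j|\le1$ on $S_x(t)$.

The matrix $(\ell_i(b_j))$ is triangular, with unit diagonal and entries of size at most two. Substitution gives
$$3^{-n}\|\xi\|_\infty\le\Big\|\sum_j\xi_jb_j\Big\|_{x,t}\le2n\|\xi\|_\infty.$$

Now let $E,E'$ be the resulting basis matrices for $t,t'$. Gaussian elimination with complete pivoting gives $E'^{-1}E=LDU$. Here $D$ is diagonal, and $L,U$ are permuted unit triangular matrices with entries of size at most one. Both $L,U$ and their inverses have norm $\lesssim1$. The columns of $EU^{-1}$ form the required basis, with $D_j=|D_{jj}|$. ∎

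## Appendix B. A convex sextic that evaluates a circuit

Take an instance of PosSLP and subtract one from its output, so that we must test nonnegativity. Arrange the circuit in layers, each containing a wire $e$ of value $1$. The first layer contains only this wire. Every later wire is a quadratic form $q_i$ in the previous layer, of the shape $ab$ or $(a\pm b)e$. Values are copied as $ae$.

Give each wire a variable, let $q_1=1$ for the first wire, and put
$$f(x)=\big\|(1+\|x\|^2)\,x-c\,q(x)\big\|^2.$$

For $c=0$, the Hessian is at least $2(1+\|x\|^2)^2I$. For $0<c\le1$, the remaining terms have degree at most five, and the absolute values of their coefficients sum to at most $c\cdot\mathrm{poly}(n)$. So $f$ is convex for a suitable $c=1/\mathrm{poly}(n)$.

For small enough $c$ of this form, the map $x\mapsto c\,q(x)/(1+\|x\|^2)$ sends the unit ball into itself. By Brouwer's theorem, $f$ has a zero. At any zero, induction shows that each layer of $x$ is a positive multiple of the corresponding layer of circuit values.

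Hence $f(x)\le0$ has a solution with $x_{\mathrm{out}}\ge0$ if and only if the output of the circuit is nonnegative. ∎

## Appendix C. Searching with one excluded index

*Proof of Lemma 6.3.* An *$s$-oracle* either stops the search or returns an index $i$ such that $a_i-p_i$ is smaller than the $s$th largest entry of $a-p$. We are given a $1$-oracle, and a $k$-oracle has to stop. We build an $s$-oracle from $\mathrm{poly}(k,\log U)$ calls to a $\lceil s/2\rceil$-oracle. Recursion to depth $\lceil\log k\rceil$ then proves the lemma.

**Experts.** On input $p$, subtract the $s$th largest entry from all entries of $a-p$, and call the result $u$. We need an index with $u_i<0$. Let $A$ index the $s$ largest entries. On $A$ we have $0\le u_j\le W:=2(U+\|p\|_\infty)$, and elsewhere $u_j\le0$.

An *expert* is a list $e=((j_1,b_1),\dots,(j_q,b_q))$, with indices $j_l$ and integers $0\le b_l\le W$. It is *true* if $j_l\in A$ and $b_l=u_{j_l}$ for every $l$. Each expert starts with weight $w_e=1$. For an integer vector $v$, put
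$$\phi_e(v)=\max\{0,\ b_1-v_{j_1},\dots,b_q-v_{j_q}\}.$$
The expert is *active* at $v$ if $\phi_e(v)>0$. It *names* $i$ at $v$ if lowering $v_i$ by one increases $\phi_e$.

For $\sigma>0$, let $v(\sigma)$ minimize $\sum_ew_e\phi_e(v)+\sigma\sum_jv_j$ over integer vectors $v\ge0$. Its entries are at most $W$. Raising all entries by one shows that the active experts have total weight at most $k\sigma$. If $v(\sigma)_i>0$, lowering that entry shows that the experts naming $i$ have total weight at least $\sigma$.

Call $v\ge0$ *good* if fewer than $\lceil s/2\rceil$ entries of $u-v$ are positive. Let $i$ be the answer of the weaker oracle at $p+v$.

- If $v$ is good, then $u_i<v_i$. No true expert names $i$, and $i$ is a correct output if $v_i=0$.
- Otherwise, at least half of the indices $j\in A$ have $u_j-v_j>\max\{0,u_i-v_i\}$. So at least half of the true experts are active, and at most a $2^{-q}$ fraction of them name $i$.

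**Rounds.** Perform $T=2^q$ rounds. In each, start with $\sigma$ equal to twice the number of experts, so that $v(\sigma)=0$. Query $p+v(\sigma)$, and halve $\sigma$ as long as the answer $i$ satisfies $v(\sigma)_i=0$.

All weights stay at least $2^{-T}$. So if such an answer occurs with $k\sigma<2^{-T}$, no expert is active. Then $v(\sigma)$ is good, and we output $i$.

Otherwise we reach a first $\sigma$ whose answer $i'$ has $v(\sigma)_{i'}>0$. Record the previous answer, obtained at $2\sigma$. Halve the weights of the experts naming $i'$ at $v(\sigma)$. Then multiply the weights of those active at $v(2\sigma)$ by $1+1/(4k)$. The total weight does not increase.

Suppose $v(2\sigma)$ fails to be good in $b$ of the rounds. The average log-weight of the true experts is then at least $b/(8k)-T2^{-q}$. It is at most the logarithm of the number of experts. Therefore
$$b\le8k\big(1+q\log(k(W+1))\big).$$
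This is less than $T/k$ for some $q=O(\log(k+\log W))$. The most frequently recorded index was then recorded in a good round, and we output it.

**Running time.** Each call makes polynomially many queries. The bound on their entries grows by a constant factor at each level of the recursion.

The objective defining $v(\sigma)$ is $L^\natural$-convex. It can therefore be minimized with $\mathrm{poly}(k,\log W)$ evaluations [Mur03, Chapter 10].

To evaluate it, enumerate the $k^q$ lists of indices. For each list, polynomially many hyperplanes divide $[0,W]^q$ into cells on which $w_e$ is constant and $\phi_e(v)$ is affine. There are $\mathrm{poly}(k,\log W)^q$ cells. Summing $\phi_e(v)$ over a cell amounts to counting lattice points in a polytope of dimension $q+1$. Barvinok's algorithm [Bar94] does this in time $(k+\log W)^{\mathrm{poly}(q)}$. The total time is quasipolynomial. ∎
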